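\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm,a4paper]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textit{#1}}}

\begin{document}
\title{Uniform rapid decay and strong convergence for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Mod(\Sigma)$ be the mapping class group of an orientable surface of finite type. We prove that the rapid decay inequality holds with one polynomial for all $k$-generated subgroups of $\Mod(\Sigma)$ and all their generating $k$-tuples. Consequently, every sequence of such subgroups that converges in the space of marked groups converges strongly, at an explicit rate.
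\end{abstract}
\maketitle

\section{Introduction}
Estimating the norm of a convolution operator is a basic problem of harmonic analysis on a discrete group. For free groups, Haagerup \cite{Ha} bounded this norm by the $\ell^2$-norm of the function times a polynomial in the radius of its support. Groups with such a bound are said to have the rapid decay property. Hyperbolic groups (\cite{J}, \cite{dH}), cocompactly cubulated groups \cite{CR} and mapping class groups \cite{BM} are examples. In these results the polynomial depends on the generating set.

The dependence matters as soon as the generators vary. Let $F_k$ be the free group of rank $k$. A \emph{$k$-marked group} is a quotient $G$ of $F_k$, and we write $\lambda_G$ for its regular representation, viewed as a representation of $F_k$. A sequence $G_j$ \emph{converges} to $G$ if, for each length, $G_j$ and $G$ eventually have the same relations of that length. It \emph{converges strongly} if moreover
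$$\lim_{j\to\infty}\|\lambda_{G_j}(a)\|=\|\lambda_G(a)\|\quad\text{for all }a\in\mathbb{C}F_k.$$
Strong convergence is not automatic, since $F_k$ is a limit of finite groups. Louder and Magee \cite{LM} obtained it for particular sequences of free quotients of a limit group, chosen so that the images of the generators grow slowly. Sequences of a similar kind were used in \cite{AGKP} to prove strict comparison for reduced $C^*$-algebras of acylindrically hyperbolic groups with rapid decay and trivial finite radical. In \cite{BO}, a rapid decay inequality common to all $C'(1/6)$ presentations gives the continuity of their spectral radii. Recently Ozawa \cite{Oz} introduced uniform exactness and proved it for a class containing free groups and limit groups. He deduced that \emph{every} convergent sequence of such groups converges strongly. To our knowledge, it was not known whether this conclusion holds for subgroups of a mapping class group.

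Let $\Sigma$ be a closed connected orientable surface with finitely many points removed, and let $\Mod(\Sigma)$ be its mapping class group. For a $k$-tuple $S$ of elements of a group, let $B_S(n)$ be the set of products of at most $n$ entries of $S$ and their inverses. We denote the left regular representation by $\lambda$.

Our main theorem makes the inequality of Behrstock and Minsky \cite{BM} independent of both the subgroup and its generators.

\begin{thm}\label{main}
There is a constant $C=C(\Sigma)$ such that for all $k,n\geq1$, every $k$-tuple $S$ in $\Mod(\Sigma)$ and every function $f$ supported in $B_S(n)$,
\begin{equation}\label{urd}
\|\lambda(f)\|\leq (n+1)^{Ck}\|f\|_2 .
\end{equation}
\end{thm}

We say that a group has \emph{uniform rapid decay} if it satisfies \eqref{urd} for some $C$. The property passes to subgroups and finite index overgroups (Lemma \ref{index}), so braid groups and right-angled Artin groups (see \cite{Ko}) have it too. When $\Mod(\Sigma)$ is infinite, the exponent cannot be smaller than $k/2$, because $\mathbb{Z}^k$ is a limit of marked infinite cyclic groups.

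The difficulty is that the entries of $S$ can be arbitrarily long. The usual proofs of rapid decay count the possible centers of a triangle with a given side, and this count grows with the length of the side. We replace centers by points taken from lists whose size depends only on the \emph{cardinality} of the support of $f$. After three such replacements, it remains to count overlapping translates of one segment along a geodesic. These translates force periodicity, and we count them with a quasimorphism. Periodicity is also the obstruction in Razborov's product theorem for free groups \cite{Ra}.

Let $\cM_k(\Sigma)$ be the closure, in the space of $k$-marked groups, of the set of marked subgroups of $\Mod(\Sigma)$. Combining \eqref{urd} with the moment argument of \cite{LM}, we obtain our second theorem.

\begin{thm}\label{strong}
Every $G\in\cM_k(\Sigma)$ satisfies \eqref{urd} with respect to its marking. Let $a\in\mathbb{C}F_k$ be supported on words of length at most $l$. If a $k$-marked group $G'$ has the same relations as $G$ up to length $4ln$, then
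\begin{equation}\label{rate}
\|\lambda_G(a)\|\leq(2ln+1)^{Ck/(2n)}\|\lambda_{G'}(a)\|.
\end{equation}
In particular, every convergent sequence in $\cM_k(\Sigma)$ converges strongly.
\end{thm}

Thus the spectral radius of the simple random walk is a continuous function on $\cM_k(\Sigma)$. For instance, if $k$ mapping classes satisfy no relation of length at most $4n$, then their spectral radius exceeds the value $\sqrt{2k-1}/k$ of the free group by a factor of at most $(2n+1)^{Ck/(2n)}$. We do not address the uniform exactness of $\Mod(\Sigma)$.

In Section \ref{sec2}, we formulate three conditions on an action on a product of hyperbolic spaces and collect the known facts about $\Mod(\Sigma)$ that we need. In Section \ref{sec3}, we construct the lists and reduce \eqref{urd} to a counting problem. In Section \ref{sec4}, we solve that problem, verify the remaining condition for $\Mod(\Sigma)$, and prove Theorems \ref{main} and \ref{strong}. The Appendix contains the construction of the quasimorphisms.

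\section{Preliminaries: hyperbolic spaces and curve graphs}\label{sec2}
Let $(X,d)$ be a geodesic space, and write $(p|q)_m=\frac12\{d(p,m)+d(m,q)-d(p,q)\}$. We assume that $X$ is $\delta$-hyperbolic for some $\delta\geq1$, i.e.
$$(p|q)_m\geq\min\{(p|z)_m,(z|q)_m\}-\delta\quad\text{for all }p,q,z,m\in X.$$
A point $m$ is \emph{$R$-between} $p$ and $q$ if $(p|q)_m\leq R$. It is an \emph{$R$-center} of a triple if it is $R$-between any two of the three points. We write $p\approx q$ if $d(p,q)=O(1)$. Implied constants may depend on the given actions and on the constants $R$, $K$ in the hypothesis of a statement. They never depend on $S$, $k$, $n$, or on the points and group elements under consideration.

\subsection{Actions on products of hyperbolic spaces}
We use the following standard facts (see \cite{CDP}).
\begin{enumerate}
\item[(H1)] A bounded number of points, together with geodesics joining them, can be mapped to a tree so that distances change by $O(1)$. In particular, two points that are $R$-between $p$ and $q$, and whose distances to $p$ differ by at most $R$, are $O(1)$-close. Every triple has an $O(1)$-center, and any two of its $R$-centers are $O(1)$-close.
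\item[(H2)] A quasi-geodesic is at bounded Hausdorff distance from any geodesic with the same endpoints.
\item[(H3)] For every $K$ there is $K_1$ such that the following holds. Suppose that $(p_{j-1}|p_{j+1})_{p_j}\leq K$ and $d(p_j,p_{j+1})\geq K_1$ for all $j\in\mathbb{Z}$. If $a,m,b$ lie in this order on a broken geodesic through the points $p_j$, then $(a|b)_m\leq K_1$.
\item[(H4)] The nearest point projection $z\mapsto\bar z$ to a quasiconvex set is coarsely Lipschitz. The projection of a geodesic $[z,z']$ has diameter at most $d(\bar z,\bar z')+O(1)$. If $d(\bar z,\bar z')$ is large, then $[z,z']$ passes $O(1)$-close to $\bar z$ and $\bar z'$, and
$$d(z,z')=d(z,\bar z)+d(\bar z,\bar z')+d(\bar z',z')+O(1).$$
\end{enumerate}

\begin{defn}
Let a group $\G$ act isometrically on $X$. An element $t\in\G$ \emph{$R$-swaps} $a$ and $b$ if $d(ta,b)\leq R$ and $d(tb,a)\leq R$. A pair $(p,q)$ is \emph{$R$-reversible} if $p$ and $q$ are both $R$-between two points $a,b$ that are $R$-swapped by an element of $\G$.
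\end{defn}
This notion is symmetric, $\G$-invariant and monotone in $R$. Taking $t=e$ shows that every pair with $d(p,q)\leq R$ is $R$-reversible.

Now let $\G$ act isometrically on geodesic $\delta$-hyperbolic spaces $X_1,\dots,X_r$ with base points $o_1,\dots,o_r$. For $a,b\in\G$, put
$$I_R(a,b)=\{u\in\G:(ao_i|bo_i)_{uo_i}\leq R\text{ for all }i\}.$$
Note that $gI_R(a,b)=I_R(ga,gb)$. We consider the following conditions.
\begin{enumerate}
\item[(A)] Each $X_i$ has finite asymptotic dimension.
\item[(M)] There is $R_0$ such that $I_{R_0}(a,b)\cap I_{R_0}(b,c)\cap I_{R_0}(c,a)\neq\emptyset$ for all $a,b,c\in\G$.
\item[(F)] For every $R$, there are only finitely many $g\in\G$ such that $(o_i,go_i)$ is $R$-reversible for all $i$.
\end{enumerate}
Theorem \ref{general} will show that they imply uniform rapid decay. The spaces $X_i$ need not be proper.

\subsection{Quasi-trees of curve graphs}\label{sec22}
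In this subsection, we assume that three times the genus of $\Sigma$ plus the number of punctures is at least $5$. A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and $\Sigma$ itself are allowed. Each domain $Y$ has a hyperbolic curve graph $\cC(Y)$ and a subsurface projection $\pi_Y$ (\cite{MM1}, \cite{MM2}). Fix a complete marking $\mu$ of $\Sigma$.

By \cite{MM2}, the distances between the projections of two given markings or multicurves are bounded over all domains where they are defined. Only finitely many of these distances exceed a constant depending on $\Sigma$. The distance formula of \cite{MM2} shows that for every $T$,
\begin{equation}\label{mm}
\{g\in\Mod(\Sigma):\operatorname{diam}(\pi_Y(\mu)\cup\pi_Y(g\mu))\leq T\text{ for all }Y\}\text{ is finite.}
\end{equation}

\begin{thm}[\cite{BBF}, \cite{BF}, \cite{HP}]\label{bbf}
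There are a partition $\bY_1\sqcup\dots\sqcup\bY_r$ of the set of domains, a finite index subgroup $\G$ of $\Mod(\Sigma)$ preserving each $\bY_i$, and isometric actions of $\G$ on hyperbolic metric graphs $X_1,\dots,X_r$, such that:
\begin{enumerate}
\item[(1)] The boundaries of two distinct domains of $\bY_i$ intersect essentially.
\item[(2)] The graphs $\cC(Y)$, $Y\in\bY_i$, embed in $X_i$ isometrically and equivariantly as disjoint totally geodesic subgraphs whose union is coarsely dense. For $Z\neq Y$, the nearest point projection of $\cC(Z)$ to $\cC(Y)$ is uniformly close to the uniformly bounded set $\pi_Y(\partial Z)$.
\item[(3)] Conditions \emph{(A)} and \emph{(M)} hold.
\end{enumerate}
\end{thm}
The spaces $X_i$ are the quasi-trees of curve graphs of Bestvina, Bromberg and Fujiwara, with the parameter of the construction chosen large. Parts (1), (2) and condition (A) are in \cite[Theorems A, B and Section 5]{BBF}, where (A) rests on \cite{BF}. Condition (M) is the theorem of Hagen and Petyt \cite{HP} that the orbit map into $\prod X_i$ is quasimedian.

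Theorem \ref{bbf} remains true for any finite index subgroup of $\G$. Intersecting $\G$ with a finite index subgroup consisting of pure mapping classes \cite{Iv}, we may assume:
\begin{equation}\label{pure}
\text{if a nonzero power of $t\in\G$ fixes the isotopy class of a curve, then so does $t$.}
\end{equation}
Finally, if $Y$ is not an annulus, then the group of isometries of $\cC(Y)$ induced by the stabilizer of $Y$ acts acylindrically. That is, for every $\varepsilon$ there are $N,L_0$ such that at most $N$ of these isometries move each of two given points at distance at least $L_0$ by at most $\varepsilon$. This is Bowditch's theorem \cite{Bo}, or the corresponding standard fact about $PSL_2(\mathbb{Z})$ when $\cC(Y)$ is the Farey graph. The constants can be taken independent of $Y$.

\section{Hubs and convolution operators}\label{sec3}
\subsection{Hubs in a hyperbolic space}
Given a finite set $A$, we attach to each point a short list of points, its \emph{hubs}, so that any point shares with each point of $A$ a hub lying between the two. Such lists come from the theory of distance labelings (\cite{Pe}, \cite{CHKZ}), where the case of trees is classical. We pass from $X$ to finitely many trees by colored covers, in the manner of \cite{BDS}.

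\begin{lem}\label{hubX}
Suppose that $X$ has finite asymptotic dimension. There is a constant $C$ such that for every finite non-empty $A\subset X$, there are sets $L(z)\subset X$, $z\in X$, with $|L(z)|\leq C\log(2|A|)$ and the following property: for all $a\in A$ and $z\in X$, some point of $L(a)\cap L(z)$ is $C$-between $a$ and $z$.
\end{lem}
\begin{proof}
\step{Step 1. Lists in a tree:} Consider a simplicial tree with at most $|A|$ marked vertices. Choose a vertex minimizing the sum of the distances to the marked vertices. Each component of its complement contains at most half of them. Put this vertex in the list of every vertex of the tree, and repeat the procedure inside each component that contains a marked vertex. Every list has at most $1+\log_2|A|$ entries, and every marked vertex is eventually chosen. On the path from a marked vertex to any other vertex, the vertex chosen first belongs to the lists of both ends.

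\step{Step 2. Construction of the trees:} Fix $o\in X$ and write $|z|=d(o,z)$ and $(z|z')=(z|z')_o$. For each $z$, fix a geodesic from $o$ to $z$, and let $z[t]$ be its point at distance $t$ from $o$. Hyperbolicity and the triangle inequality give
\begin{equation}\label{rays}
(z|z')\geq t\ \Rightarrow\ d(z[t],z'[t])\leq4\delta,\qquad (z|z')\geq t-\tfrac12d(z[t],z'[t]).
\end{equation}
By assumption, $X$ is covered by finitely many families of uniformly bounded sets, where distinct members of one family are more than $12\delta$ apart. Replace each member by its closed $4\delta$-neighborhood. The members now have diameter at most some $B$, distinct members of one family are more than $4\delta$ apart, and any two points at distance at most $4\delta$ lie in a common member. Put $\Lambda=B+8\delta$.

Fix one family $\cU$. For $j\geq1$, say that $z,z'$ are \emph{linked at level $j$} if $|z|,|z'|\geq j\Lambda$ and one member of $\cU$ contains both $z[j\Lambda]$ and $z'[j\Lambda]$. Let $\sim_j$ be the equivalence relation on $\{z:|z|\geq j\Lambda\}$ generated by the links of level at least $j$. Let $\sim_0$ have $X$ as its only class. We claim that
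\begin{equation}\label{class}
z\sim_jz'\ \Rightarrow\ d(z[j\Lambda],z'[j\Lambda])\leq\Lambda.
\end{equation}
For chains of links with levels in $[j,J]$, we argue by downward induction on $j$. The ends $w,w'$ of a chain with levels in $[j+1,J]$ satisfy $(w|w')\geq j\Lambda$ by induction and \eqref{rays}. Hence $d(w[j\Lambda],w'[j\Lambda])\leq4\delta$. It follows that all level $j$ links of a chain with levels in $[j,J]$ use the same member of $\cU$. This gives \eqref{class}, as $4\delta+B+4\delta=\Lambda$.

Let $T_\cU$ be the rooted tree whose vertices of level $j$ are the $\sim_j$-classes, the parent of a class being the $\sim_{j-1}$-class containing it. Let $v(z)$ be the class of $z$ at level $\lfloor|z|/\Lambda\rfloor$. For a vertex $v$ of level $j$, choose $z\in v$ and put $\iota(v)=z[j\Lambda]$.

\step{Step 3. Definition of the lists:} Apply Step 1 to $T_\cU$ with the vertices $v(a)$, $a\in A$, marked. Let $L(z)$ be the union over all $\cU$ of the images under $\iota$ of the list of $v(z)$.

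Given $a\in A$ and $z\in X$, let $j_0=\lfloor(a|z)/\Lambda\rfloor$. By \eqref{rays}, $a\sim_{j_0}z$ for some family $\cU$. The lists of $v(a)$ and $v(z)$ in $T_\cU$ share a vertex $v$ of the path joining them. It is an ancestor of $v(a)$ or of $v(z)$, say of $v(a)$, and has level $j\geq j_0$. By \eqref{class}, $\iota(v)$ is within $\Lambda$ of $a[j\Lambda]$. Finally,
$$(a|z)_{a[j\Lambda]}=(a|z)-(a[j\Lambda]\,|\,z)\leq(a|z)-\min\{j\Lambda,(a|z)\}+\delta\leq\Lambda+\delta.$$
Thus $\iota(v)$ is $(2\Lambda+\delta)$-between $a$ and $z$.
\end{proof}

\subsection{Hubs in the group}
For the rest of Section \ref{sec3}, we assume (A) and (M). A tuple of hubs, one from each $X_i$, may be far from the orbit of $\G$. The next lemma, a form of the Helly property (compare \cite{HP}), moves it to the orbit.

\begin{lem}\label{helly}
For every $R$ there is $R'$ such that the following holds. For each $\mathbf{u}=(u_i)\in\prod X_i$, there is $\rho(\mathbf u)\in\G$ which lies in $I_{R'}(a,z)$ for every pair $(a,z)\in\G^2$ such that $(ao_i|zo_i)_{u_i}\leq R$ for all $i$.
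\end{lem}
\begin{proof}
Let $\mathcal P$ be the set of these pairs, which we may assume non-empty. Let $\gamma_i$ be a geodesic from $o_i$ to $u_i$. For $P=(a,z)\in\mathcal P$, put $t_i(P)=\min\{(ao_i|zo_i)_{o_i},d(o_i,u_i)\}$. In a tree with $R=0$, the geodesic $\gamma_i$ enters $[ao_i,zo_i]$ at time $t_i(P)$ and stays there. Hence (H1) gives:
\begin{enumerate}
\item[(i)] if $t\geq t_i(P)-1$, then $\gamma_i(t)$ is $O(1)$-between $ao_i$ and $zo_i$;
\item[(ii)] for every $t$, the point $\gamma_i(\max\{t,t_i(P)\})$ is an $O(1)$-center of $(ao_i,zo_i,\gamma_i(t))$.
\end{enumerate}
For each $i$, choose $P_i=(a_i,z_i)$ with $t_i(P_i)\geq\sup_{\mathcal P}t_i-1$. Put $g_0=e$. For $1\leq j\leq r$, let $g_j$ be an element given by (M) for the triple $(a_j,z_j,g_{j-1})$. By (ii) and induction on $j\leq r$,
$$g_jo_i\approx\gamma_i\Bigl(\max_{l\leq j}t_i(P_l)\Bigr)\quad\text{for all }i.$$
By (i), the element $\rho(\mathbf u)=g_r$ has the required property.
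\end{proof}

\begin{prop}\label{hubG}
There are constants $C,R_1$ such that for every finite non-empty $A\subset\G$, there are sets $L_A(z)\subset\G$, $z\in\G$, with $|L_A(z)|\leq C\log^r(2|A|)$ and
$$L_A(a)\cap L_A(z)\cap I_{R_1}(a,z)\neq\emptyset\quad\text{for all }a\in A,\ z\in\G.$$
\end{prop}
\begin{proof}
Let $L_i$ be the lists of Lemma \ref{hubX} for $Ao_i\subset X_i$. Put $L_A(z)=\rho\bigl(\prod_iL_i(zo_i)\bigr)$, where $\rho$ is given by Lemma \ref{helly}.
\end{proof}

\subsection{Decomposition of a convolution operator}
We call $x^{-1}y$ the \emph{label} of a pair $(x,y)\in\G^2$. For $\cE\subset\G^2$, let $\kappa(\cE)$ be the least constant such that
$$\sum_{(x,y)\in\cE}f(x^{-1}y)\xi(x)\eta(y)\leq\kappa(\cE)\|f\|_2\|\xi\|_2\|\eta\|_2$$
for all non-negative $f,\xi,\eta\in\ell^2(\G)$.

\begin{lem}\label{block}
\begin{enumerate}
\item[(1)] Let $\cE=\bigcup_u\cE_u$. Suppose that each label occurs in at most $M$ of the sets $\cE_u$, and so does each first entry. Then $\kappa(\cE)\leq M\sup_u\kappa(\cE_u)$. The same holds with second entries in place of first entries.
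\item[(2)] If each $y$ is the second entry of at most $N$ pairs of $\cE$, then $\kappa(\cE)\leq\sqrt N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $f_u$ and $\xi_u$ be the restrictions of $f$ and $\xi$ to the labels and the first entries of $\cE_u$. By the Cauchy--Schwarz inequality, $\sum_u\|f_u\|_2\|\xi_u\|_2\leq M\|f\|_2\|\xi\|_2$.

(2) We have $\sum_\cE f(x^{-1}y)^2\xi(x)^2\leq\|f\|_2^2\|\xi\|_2^2$ and $\sum_\cE\eta(y)^2\leq N\|\eta\|_2^2$. Apply the Cauchy--Schwarz inequality again.
\end{proof}

A sequence $(a_0,\dots,a_4)$ in $X$ is \emph{$R$-aligned} if $\sum_{j=1}^4d(a_{j-1},a_j)\leq d(a_0,a_4)+R$. A sequence $(g_0,\dots,g_4)$ in $\G$ is $R$-aligned if $(g_0o_i,\dots,g_4o_i)$ is $R$-aligned for every $i$. For finite $A\subset\G$, put
$$N(A)=\max_{y,u,v,w\in\G}\bigl|\{x\in yA^{-1}:(y,xu,yv,xw,e)\text{ is $6R_1$-aligned}\}\bigr|.$$

\begin{prop}\label{reduction}
There is a constant $C$ such that for every function $f$ supported in a finite non-empty set $A\subset\G$,
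$$\|\lambda(f)\|\leq C\log^{3r}(2|A|)\,N(A)^{1/2}\,\|f\|_2 .$$
\end{prop}
\begin{proof}
Let $\cE=\{(x,y):x^{-1}y\in A\}$. Left and right convolution by $f$ have the same norm, so $\|\lambda(f)\|\leq\kappa(\cE)\|f\|_2$. Write $g=x^{-1}y$ and $I=I_{R_1}$, and define
\begin{align*}
\cE_u&=\{(x,y)\in\cE: u\in L_A(g)\cap L_A(x^{-1})\cap I(g,x^{-1})\},\\
\cE_{u,v}&=\{(x,y)\in\cE_u: v\in L_{A^{-1}u}(g^{-1}u)\cap L_{A^{-1}u}(y^{-1})\cap I(g^{-1}u,y^{-1})\},\\
\cE_{u,v,w}&=\{(x,y)\in\cE_{u,v}: w\in L_{Av}(gv)\cap L_{Av}(x^{-1})\cap I(gv,x^{-1})\}.
\end{align*}
By Proposition \ref{hubG}, we have $\cE=\bigcup_u\cE_u$, $\cE_u=\bigcup_v\cE_{u,v}$ and $\cE_{u,v}=\bigcup_w\cE_{u,v,w}$. Each of these unions satisfies the hypothesis of Lemma \ref{block} (1) with $M=C\log^r(2|A|)$. The first and third do so for first entries, and the second for second entries. Hence
$$\kappa(\cE)\leq M^3\sup_{u,v,w}\kappa(\cE_{u,v,w}).$$
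If $(x,y)\in\cE_{u,v,w}$, then left translation by $x$, $y$ and $x$, respectively, gives
$$xu\in I(y,e),\qquad yv\in I(xu,e),\qquad xw\in I(yv,e).$$
Adding the three defining inequalities in each $X_i$, we find that $(y,xu,yv,xw,e)$ is $6R_1$-aligned. By Lemma \ref{block} (2), $\kappa(\cE_{u,v,w})\leq N(A)^{1/2}$.
\end{proof}

\section{Rapid decay of mapping class groups}\label{sec4}
\subsection{Overlapping translates of a segment}
In this subsection, we bound $N(B_S(n))$ by a polynomial in $n$. We first treat an action of $\G$ on a single space $X$. A \emph{quasi-cocycle of defect $\Delta$} is a $\G$-invariant antisymmetric function $\phi:X^2\to\mathbb{R}$ such that $|\phi(a,b)+\phi(b,c)-\phi(a,c)|\leq\Delta$ for all $a,b,c$. What matters in the next lemma is that $\Delta$ does not depend on $\tau$.

\begin{lem}\label{axis}
For every $K$ there are $R_*$ and $\Delta$ such that the following holds. Let $c\in\G$ and $p\in X$, and put $\tau=d(p,cp)$. Suppose that $(p|c^2p)_{cp}\leq K$ and that $(p,cp)$ is not $R_*$-reversible. Then there is a quasi-cocycle $\phi$ of defect $\Delta$ such that
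\begin{equation}\label{slope}
|\phi(z,z')|\geq\frac{d(z,z')}{\tau}-\Delta
\end{equation}
whenever $d(z,cz)\leq\tau+K$ and $d(z',cz')\leq\tau+K$.
\end{lem}
\begin{proof}
The implied constants below do not depend on $R_*$, which is chosen last. Since $\tau>R_*$, we may assume that $\tau$ is large compared with all of them.

\step{Step 1. The axis of $c$:} Put $p_j=c^jp$, and let $\alpha$ be the broken geodesic $\bigcup_jc^j[p_0,p_1]$, oriented by increasing $j$. By (H3), $(a|b)_m\leq K_1$ for $a,m,b$ in this order on $\alpha$. Thus each subpath of $\alpha$ is at Hausdorff distance $O(1)$ from a geodesic, and $d(m,cm)\geq\tau-2K_1$ for $m\in\alpha$. By (H4),
$$d(z,cz)\geq2d(z,\alpha)+\tau-O(1)\quad\text{for all }z\in X.$$
Hence the points $z,z'$ of the statement are $O(1)$-close to $\alpha$.

Put $W=2K_1+10$ and $D=d(p_0,p_{10})=10\tau+O(1)$. Let $\vec d$ and $\phi(a,b)=\vec d(b,a)-\vec d(a,b)$ be associated with $W$ and the pair $(p_0,p_{10})$ as in the Appendix. By Lemma \ref{ef}, $\phi$ is a quasi-cocycle of defect $O(1)$ and is $2$-Lipschitz in each variable. So it suffices to prove that
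\begin{equation}\label{onaxis}
\phi(m,m')\geq d(m,m')/\tau-O(1)\quad\text{if $m$ precedes $m'$ on $\alpha$}.
\end{equation}

\step{Step 2. The forward direction:} If no $p_j$ lies between $m$ and $m'$ on $\alpha$, then $d(m,m')\leq\tau$. Otherwise, let $p_i,\dots,p_l$ be those that do, and put $J=\lfloor(l-i)/10\rfloor$. Then $d(m,m')\leq(10J+11)\tau$. The chain $m,p_i,p_{i+10},\dots,p_{i+10J},m'$ has at least $J$ special steps, and its length is at most $d(m,m')+2K_1(J+1)$. In both cases,
\begin{equation}\label{forward}
\vec d(m,m')\leq d(m,m')-d(m,m')/\tau+2K_1+11 .
\end{equation}

\step{Step 3. The backward direction:} We claim that an efficient chain from $m'$ to $m$ has no special step. This gives $\vec d(m',m)\geq d(m,m')-1$, which together with \eqref{forward} proves \eqref{onaxis}.

Suppose that $(tp_0,tp_{10})$ is a step of such a chain, with $t\in\G$. By Lemma \ref{ef} and (H2), there are points $a,b$ of $\alpha$ between $m$ and $m'$ with $tp_0\approx a$ and $tp_{10}\approx b$. If $a$ preceded $b$, then the path of the chain would return close to $a$ on its way from $tp_{10}$ to $m$. It would then have a subpath of length at least $D$ with $O(1)$-close ends, contrary to Lemma \ref{ef} (1). So $b$ precedes $a$.

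Replacing $t,a,b$ by $c^jt,c^ja,c^jb$, we may assume that $b\in[p_0,p_1]$. Put $s=d(p_0,b)\leq\tau$, and let $\eta$ be a geodesic from $p_0$ to $p_{20}$. Then $p_{10}\approx\eta(D)$, $b\approx\eta(s)$ and $a\approx\eta(s+D)$. Therefore
$$t\eta(0)\approx\eta(s+D),\qquad t\eta(D)\approx\eta(s).$$
Geodesics with close endpoints stay close, so $t\eta(s)\approx\eta(D)$. Thus $t$ swaps $\eta(s)$ and $\eta(D)$ up to $O(1)$. The points $p_2\approx\eta(2\tau)$ and $p_3\approx\eta(3\tau)$ are $O(1)$-between them. Hence $(p_2,p_3)=c^2(p,cp)$ is $O(1)$-reversible, which is a contradiction when $R_*$ is large.
\end{proof}

\begin{lem}\label{slide}
For every $R$ there are $R_*$ and $C$ such that the following holds. Let $a,z,a',p,q\in X$, let $y\in\G$, and let $S$ be a $k$-tuple in $\G$. Then the set
$$H=\{x\in yB_S(n):(a,xp,z,xq,a')\text{ is $R$-aligned}\}$$
can be partitioned into at most $C(2n+1)^{k+1}$ subsets so that $(xp,x'p)$ is $R_*$-reversible whenever $x,x'$ lie in the same subset.
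\end{lem}
\begin{proof}
\step{Step 1. Periodicity:} Let $\sigma:[0,\ell]\to X$ be a geodesic from $p$ to $q$, and put $b(x)=d(a,xp)$. For $x\in H$, alignment gives $d(xp,z)\leq\ell+R$ and
$$d(a,z)-\ell-R\leq b(x)\leq d(a,z)+R.$$
If $\ell\leq2R$, then one subset suffices, provided that $R_*\geq6R$. Otherwise, we divide $H$ into $20$ parts on each of which $b$ varies by at most $\ell/10$. Let $H'$ be one of them.

For $x\in H$ and $s\in[0,\ell]$, the point $x\sigma(s)$ is $R$-between $a$ and $a'$, and its distance to $a$ lies in $[b(x)+s-R,b(x)+s]$. By (H1),
\begin{equation}\label{shift}
x'\sigma(s)\approx x\sigma\bigl(s+b(x')-b(x)\bigr)
\end{equation}
for $x,x'\in H'$, whenever both sides are defined. With $m=\sigma(\ell/2)$, it follows that
\begin{equation}\label{gaps}
d(xp,x'p)=|b(x)-b(x')|+O(1),\qquad d(xm,x'm)=|b(x)-b(x')|+O(1).
\end{equation}

We may assume that some pair $(x_0p,x_1p)$ with $x_0,x_1\in H'$ is not $R_*$-reversible. Choose one for which $\tau=d(x_0p,x_1p)$ is minimal, ordered so that $t=b(x_1)-b(x_0)\geq0$. Note that $\tau>R_*$. Put $c=x_1x_0^{-1}$ and $\beta=x_0\sigma$. By \eqref{shift}, $c\beta(s)\approx\beta(s+t)$ for $0\leq s\leq9\ell/10$, and each point $xm$ with $x\in H'$ is $O(1)$-close to $\beta([2\ell/5,3\ell/5])$. So there is $K$, depending only on $R$ and $\delta$, such that
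$$(x_0p\,|\,c^2x_0p)_{cx_0p}\leq K,\qquad d(xm,cxm)\leq\tau+K\quad(x\in H').$$
Let $R_*$ be at least the constant of Lemma \ref{axis} for this $K$. Let $\phi$ and $\Delta$ be given by that lemma for $c$ and $x_0p$.

\step{Step 2. Values of a quasimorphism on $B_S(n)$:} The function $h(g)=\phi(m,gm)$ satisfies $h(g^{-1})=-h(g)$ and $|h(gg')-h(g)-h(g')|\leq\Delta$. Write $S=(s_1,\dots,s_k)$. For $g\in B_S(n)$, the value $h(g)$ is within $n\Delta$ of $\sum_jn_jh(s_j)$ for some integers $n_j\in[-n,n]$. Hence $h(B_S(n))$ is covered by $O((2n+1)^{k+1})$ intervals of length one.

Divide $H'$ according to the interval containing $h(y^{-1}x)=\phi(ym,xm)$. For $x,x'$ in the same part, $|\phi(xm,x'm)|\leq1+\Delta$. By \eqref{slope} and \eqref{gaps}, $|b(x)-b(x')|=O(\tau)$. Divide each part into $O(1)$ subsets on which $b$ varies by at most $\tau/2$. For $x,x'$ in one of these, $d(xp,x'p)\leq\tau/2+O(1)<\tau$ if $R_*$ is large. By the minimality of $\tau$, the pair $(xp,x'p)$ is $R_*$-reversible.
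\end{proof}

\begin{thm}\label{general}
Suppose that $\G$ acts isometrically on geodesic hyperbolic spaces $X_1,\dots,X_r$ and that \emph{(A)}, \emph{(M)} and \emph{(F)} hold. Then $\G$ has uniform rapid decay.
\end{thm}
\begin{proof}
Let $A=B_S(n)=A^{-1}$. Fix $y,u,v,w\in\G$, and let $H$ be the set of $x\in yA$ for which $(y,xu,yv,xw,e)$ is $6R_1$-aligned. Apply Lemma \ref{slide} in each $X_i$ with
$$(a,z,a',p,q)=(yo_i,yvo_i,o_i,uo_i,wo_i),$$
and take the common refinement of the resulting partitions of $H$. It has $O((2n+1)^{r(k+1)})$ parts. If $x,x'$ lie in the same part and $g=(xu)^{-1}x'u$, then $(o_i,go_i)$ is $R_*$-reversible for all $i$. By (F), the parts have bounded cardinality. Thus $N(A)=O((2n+1)^{r(k+1)})$.

Since $\log(2|A|)\leq3kn$, Proposition \ref{reduction} gives
$$\|\lambda(f)\|\leq C(kn)^{3r}(2n+1)^{r(k+1)/2}\|f\|_2$$
for $f$ supported in $A$. As $kn\leq(n+1)^k$ and $n+1\geq2$, this implies \eqref{urd}.
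\end{proof}

\subsection{Reversible pairs in quasi-trees of curve graphs}
In this subsection, $\G$ and $X_i$ are as in Section \ref{sec22}, and we verify (F). Pure mapping classes also serve to rule out reversals of axes in \cite{BBF2}. Here we need a statement about finite segments, with uniform constants.

\begin{lem}\label{curve}
For every $R$ there is $T_0$ such that, if $t\in\G$ preserves a domain $Y$ and $R$-swaps two points $a,b\in\cC(Y)$, then $d(a,b)\leq T_0$.
\end{lem}
\begin{proof}
We may assume that $a$ and $b$ are vertices. Suppose first that $Y$ is an annulus. The algebraic intersection number $a\cdot b$ is antisymmetric, is additive up to an error $1$, and satisfies $d(a,b)=|a\cdot b|+O(1)$ (\cite{MM2}, Section 2.4). It is invariant under $t$, which preserves the orientation. Thus $a\cdot b=ta\cdot tb=b\cdot a+O(1)$, and $d(a,b)=O(1)$.

Now suppose that $Y$ is not an annulus. Let $\eta:[-L,L]\to\cC(Y)$ be a geodesic from $a$ to $b$, so that $t\eta(s)\approx\eta(-s)$. Fix an integer $N$, to be specified. For $0\leq j\leq N$, the element $t^{2j}$ moves $a$ and $b$ by at most $2NR$. If $L$ is large in terms of $N$, then (H1) gives numbers $\sigma_j$ with
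$$t^{2j}\eta(s)\approx\eta(s+\sigma_j)\quad\text{for }|s|\leq L/2,$$
where the implied constant does not depend on $N$. Since $t$ commutes with $t^{2j}$, it moves $t^{2j}\eta(0)$ by $d(t\eta(0),\eta(0))=O(1)$. On the other hand, it moves $\eta(\sigma_j)$ by $2|\sigma_j|+O(1)$. So $\sigma_j=O(1)$, and all these powers move both points $\eta(\pm L/2)$ by at most some $\varepsilon$ independent of $N$.

Take for $N$ the acylindricity constant for $\varepsilon$. If $L$ is large, two of the $N+1$ powers induce the same isometry. Then a nonzero power of $t$ fixes every curve of $Y$, and so does $t$ by \eqref{pure}. This forces $2L\leq R$. Hence $L$ is bounded in terms of $R$.
\end{proof}

Fix $i$. For $Y\in\bY_i$, let $d_Y(a,b)$ be the diameter of the union of the nearest point projections of $a$ and $b$ to $\cC(Y)$. Each of $a,b$ may be a point of $X_i$ or a domain $Z\in\bY_i\setminus\{Y\}$, which stands for the set $\cC(Z)$. These quantities are $\G$-equivariant and satisfy the triangle inequality. There is a constant $\theta>0$ such that
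\begin{equation}\label{behr}
\min\{d_Y(a,Z),d_Z(a,Y)\}\leq\theta
\end{equation}
whenever $Y\neq Z$ and $a$ is a point or a third domain. Indeed, if $a$ is a point and $d_Y(a,Z)$ is large, then by (H4) a shortest path from $a$ to $\cC(Z)$ passes close to $\cC(Y)$. So its endpoint is close to the projection of $\cC(Y)$ to $\cC(Z)$.

By Theorem \ref{bbf} (2) and the facts recalled before \eqref{mm}, we may enlarge $\theta$ so that for any two points $a,b$, only finitely many $Y$ satisfy $d_Y(a,b)>\theta$. The same facts show that the projection of $o_i$ to $\cC(Y)$ is uniformly close to $\pi_Y(\mu)$. By equivariance,
\begin{equation}\label{compare}
d_Y(o_i,go_i)=\operatorname{diam}(\pi_Y(\mu)\cup\pi_Y(g\mu))+O(1)\quad(g\in\G,\ Y\in\bY_i).
\end{equation}

\begin{prop}\label{noflip}
For every $R$ there is $T$ such that each $R$-reversible pair $(p,q)$ in $X_i$ satisfies $d_Y(p,q)\leq T$ for all $Y\in\bY_i$. In particular, \emph{(F)} holds.
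\end{prop}
\begin{proof}
The last assertion follows from the first by \eqref{compare} and \eqref{mm}. Let $t\in\G$ be an element that $R$-swaps $a$ and $b$, where $p$ and $q$ are $R$-between $a$ and $b$. By (H4), $d_Y(p,q)\leq d_Y(a,b)+O(1)$, so it suffices to bound $d_Y(a,b)$. If $tY=Y$, then $t$ swaps the projections of $a$ and $b$ to $\cC(Y)$ up to $O(1)$, and Lemma \ref{curve} applies.

Assume that $tY\neq Y$, and put $Y_j=t^jY$. These domains are pairwise distinct. Otherwise $t$ would fix the boundary curves of $Y$ by \eqref{pure}, contrary to Theorem \ref{bbf} (1). We derive a contradiction when $d_Y(a,b)$ is sufficiently large.

Call a domain $Z\in\bY_i$ \emph{large} if $d_Z(a,b)>4\theta$. For distinct large domains, write $Z<Z'$ if
$$d_Z(Z',b)\leq\theta\quad\text{and}\quad d_{Z'}(Z,a)\leq\theta.$$
One of $Z<Z'$ and $Z'<Z$ holds. Indeed, $d_Z(a,Z')>\theta$ or $d_Z(b,Z')>\theta$, and two applications of \eqref{behr} give $Z<Z'$ in the first case and $Z'<Z$ in the second.

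\step{Step 1. Three successive translates:} For $j=0,1,2$, we have $d_{Y_j}(a,b)\geq d_Y(a,b)-O(1)$, so these three domains are large. Exchanging $a$ and $b$ if necessary, assume that $Y_0<Y_1$. Applying $t$ to $d_{Y_0}(Y_1,b)\leq\theta$ gives $d_{Y_1}(Y_2,a)=O(1)$. Hence $d_{Y_1}(Y_2,b)>\theta$, and $Y_2<Y_1$.

If $Y_0<Y_2$, then $d_{Y_2}(Y_0,Y_1)\geq d_{Y_2}(a,b)-2\theta$, and we put $Z_j=Y_j$. If $Y_2<Y_0$, then $d_{Y_0}(Y_2,Y_1)\geq d_{Y_0}(a,b)-2\theta$, and we put $Z_j=Y_{2-j}$. In both cases $Z_0$ and $Z_1$ are large, and by equivariance
\begin{equation}\label{nested}
d_{Z_{j+2}}(Z_j,Z_{j+1})>6\theta\quad\text{for all }j\geq0.
\end{equation}

\step{Step 2. Infinitely many large domains:} Suppose that $Z_j$ and $Z_{j+1}$ are large. Name them $Z,Z'$ so that $Z<Z'$, and put $V=Z_{j+2}$. By \eqref{nested} and \eqref{behr}, $d_Z(V,Z')\leq\theta$. Hence $d_Z(a,V)\geq d_Z(a,b)-2\theta>\theta$, and \eqref{behr} gives $d_V(a,Z)\leq\theta$. Symmetrically, $d_V(b,Z')\leq\theta$. By \eqref{nested}, $V$ is large. Thus every $Z_j$, $j\geq0$, is large, whereas there are only finitely many large domains.
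\end{proof}

\subsection{Strong convergence}
We now complete the proofs of the two theorems of the introduction.

\begin{lem}\label{index}
Uniform rapid decay passes to subgroups and to finite index overgroups.
\end{lem}
\begin{proof}
A function supported in a subgroup has the same operator norm in the subgroup as in the whole group. This proves the first assertion.

Let $\G$ have uniform rapid decay and index $q$ in $G$, and let $S$ be a $k$-tuple in $G$. Choose representatives $T\ni e$ for the right cosets of $\langle S\rangle\cap\G$ in $\langle S\rangle$, and let $\overline g$ denote the representative of $g$. The elements $ts(\overline{ts})^{-1}$, with $t\in T$ and $s$ an entry of $S$, form a tuple $S'$ of at most $qk$ elements of $\G$. Schreier rewriting gives $B_S(n)\subset B_{S'}(n)T$. Splitting a function $f$ supported in $B_S(n)$ along the cosets, we obtain $\|\lambda(f)\|\leq\sqrt q\,(n+1)^{Cqk}\|f\|_2$.
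\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Sigma$ is as in Section \ref{sec22}, then $\G$ satisfies (A), (M) and (F) by Theorem \ref{bbf} and Proposition \ref{noflip}. Theorem \ref{general} and Lemma \ref{index} give the result. For the remaining surfaces, $\Mod(\Sigma)$ is finite or virtually free. Since finitely generated free groups embed in the mapping class group of genus two, Lemma \ref{index} covers these cases as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
The inequality \eqref{urd} says that $\|f*\xi\|_2\leq(n+1)^{Ck}\|f\|_2\|\xi\|_2$ for all finitely supported $\xi$. Once $f$ and $\xi$ are lifted to $F_k$, both sides depend only on the relations up to some length. Hence \eqref{urd} passes to every $G\in\cM_k(\Sigma)$.

The element $b=(a^*a)^n$ is supported on words of length at most $2ln$. Its images $b_G\in\mathbb{C}G$ and $b_{G'}\in\mathbb{C}G'$ have the same $\ell^2$-norm, because two such words are equal in $G$ exactly when they are equal in $G'$. Therefore
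$$\|\lambda_G(a)\|^{2n}=\|\lambda_G(b)\|\leq(2ln+1)^{Ck}\|b_{G'}\|_2\leq(2ln+1)^{Ck}\|\lambda_{G'}(a)\|^{2n},$$
which is \eqref{rate}. If $G_j\to G$ in $\cM_k(\Sigma)$, then for fixed $n$ and large $j$ the inequality \eqref{rate} applies to both $(G_j,G)$ and $(G,G_j)$. Letting $j\to\infty$ and then $n\to\infty$ gives $\|\lambda_{G_j}(a)\|\to\|\lambda_G(a)\|$.
\end{proof}

\appendix
\section{Counting quasimorphisms with uniform defect}
This appendix gives the construction of Epstein and Fujiwara (\cite{EF}, \cite{Fu}) in the form used in Lemma \ref{axis}. We include the proof to show that the constants do not depend on the segment being counted.

Let $\G$ act isometrically on $X$, let $W\geq1$, and let $p,q\in X$ satisfy $d(p,q)\geq2W$. A \emph{chain} from $a$ to $b$ is a finite sequence $a=a_0,\dots,a_N=b$. Its \emph{path} is obtained by joining consecutive points by geodesics. A step $(a_{j-1},a_j)$ is \emph{special} if it equals $(tp,tq)$ for some $t\in\G$. The \emph{cost} of a chain is the length of its path minus $W$ times the number of special steps. Let $\vec d(a,b)$ be the infimum of the costs of chains from $a$ to $b$. Such a chain is \emph{efficient} if its cost is at most $\vec d(a,b)+1$.

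\begin{lem}\label{ef}
\begin{enumerate}
\item[(1)] In the path of an efficient chain, a subpath from $z$ to $z'$ has length at most $2d(z,z')+4W+2$.
\item[(2)] The function $\phi(a,b)=\vec d(b,a)-\vec d(a,b)$ is $2$-Lipschitz in each variable. It is a quasi-cocycle whose defect depends only on $\delta$ and $W$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $\vec d$ is $\G$-invariant and satisfies the triangle inequality. The cost of a chain is at least half its length, so $d/2\leq\vec d\leq d$. In particular, $\vec d$ is $1$-Lipschitz in each variable. Inserting a point of the path into a chain raises the cost by at most $W$.

(1) Insert $z$ and $z'$. The new chain has cost at most $\vec d(a,b)+2W+1$. Hence its part from $z$ to $z'$ has cost at most $d(z,z')+2W+1$, and length at most twice that.

(2) Let $m$ be $O(1)$-between $a$ and $b$. By (1) and (H2), the path of an efficient chain from $a$ to $b$ contains a point $O(1)$-close to $m$. Inserting that point shows that $\vec d(a,b)=\vec d(a,m)+\vec d(m,b)+O(1)$. The same holds with $a$ and $b$ exchanged, so
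$$\phi(a,b)=\phi(a,m)-\phi(b,m)+O(1).$$
Apply this to the three sides of a triangle, with $m$ an $O(1)$-center, and add.
\end{proof}

\end{document}
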